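# A Curse of Dimensionality for Sequential Calibration via Balanced Inverse Weighting

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sequential forecasts of an outcome with $K$ classes can be made calibrated on every sequence, with cumulative error of order $T^{1-1/(K+1)}$ after $T$ rounds. Known lower bounds leave open whether this exponent must approach one as $K$ grows. We show that it must. Every randomized forecaster incurs, on some fixed sequence, expected error at least $cK^{-5/2}T^{1-C(\log K)^{4/3}/K^{1/3}}$. The bound holds for the smooth calibration error, and so extends to the distance from calibration, the usual $\ell_1$ error, and Brier swap regret. The proof uses an exact balance property resembling that of calibrated inverse propensity weights: within each level set of the forecasts, we construct bounded, exactly balanced weights that prevent residuals from cancelling. For binary outcomes, a monotone weight function shows that the minimax distance from calibration has order $\sqrt T$.

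**Keywords:** sequential calibration, lower bounds, inverse probability weighting, balancing, swap regret

## 1. Introduction

### 1.1 Background

Probability forecasts are calibrated if, among the rounds in which a given forecast was issued, the empirical distribution of the outcomes matches that forecast (Dawid, 1982). Foster and Vohra (1997, 1998) showed that a randomized forecaster can achieve this asymptotically on every sequence of outcomes. With $K$ classes, the classical constructions round forecasts to a grid and attain cumulative error $T^{1-1/(K+1)}$, up to logarithms (Mannor and Stoltz, 2010). They therefore need about $\varepsilon^{-(K+1)}$ rounds to reach average error $\varepsilon$.

Recent work shows that these rates can be improved. Dagan et al. (2025) beat the exponent $2/3$ for binary outcomes, and Peng (2025) showed that $K^{\tilde O(1/\varepsilon^2)}$ rounds suffice. This raises a basic question. Could a better forecaster attain error $T^{0.9}$, say, for every fixed $K$, with the number of classes entering only through a constant? The existing lower bounds fall into two groups, and neither answers it.

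Binary lower bounds fix $K=2$ and let $T$ grow. Qiao and Valiant (2021) proved a bound of order $T^{0.528}$, which Dagan et al. (2025) raised to $T^{0.543}$. These apply to every $K$, but their exponents do not improve with $K$. For the more lenient distance from calibration (Błasiok et al., 2023), Qiao and Zheng (2024) placed the binary minimax rate between $T^{1/3}$ and $T^{1/2}$ and left the gap open.

High-dimensional lower bounds let $K$ grow as $\varepsilon$ decreases. In that regime, Peng (2025) showed that $K^{\tilde\Omega(\log(1/\varepsilon))}$ rounds are necessary. Fishelson et al. (2025a) showed that $\exp\{\mathrm{poly}(1/\varepsilon)\}$ rounds are necessary when $K\ge\mathrm{poly}(1/\varepsilon)$. These constructions need more dimensions to reach smaller errors, so they give no exponent in $T$ for a fixed number of classes.

### 1.2 Contributions of this work

We answer the question in the negative. The minimax exponent lies between
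$$1-\frac{C(\log K)^{4/3}}{K^{1/3}}\qquad\text{and}\qquad 1-\frac1{K+1},$$
so it tends to one at a polynomial rate in $K$. For small $\varepsilon$, calibration requires $\varepsilon^{-\tilde\Omega(K^{1/3})}$ rounds. We know of no earlier lower bound, at fixed $K$, whose exponent approaches one. The result holds against outcomes chosen in advance, and for the weak notion of calibration of Kakade and Foster (2008). We also close the gap of Qiao and Zheng (2024) by a short separate argument.

Our weights resemble those in the work of van der Laan et al. (2025) on isotonic calibration of inverse propensity weights. They fit the weights with a quadratic loss tailored to inverse probabilities, also used by Zhao (2019), and derive from its first-order conditions exact balance within level sets of a score. We instead use exactly balanced weights to prove that a forecaster is miscalibrated. A similar order restriction appears only in our binary result. One step of the multiclass argument, the second balance equation in (3), follows their use of a tailored loss.

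Several other ingredients have precedents. Adversaries that traverse a tree of time intervals are due to Dagan et al. (2024) and Peng and Rubinstein (2024). Daskalakis et al. (2024) combined such trees with nearly orthogonal vectors, and their bound underlies that of Fishelson et al. (2025a). Qiao and Valiant (2021) amplified a small one-dimensional game by nesting it inside itself. Our martingale weights resemble the consistent price systems of mathematical finance (Schachermayer, 2004).

Our argument differs from this work in two respects. First, we prove an inequality for each level set separately, and it allows arbitrary residuals when the outcome distribution comes close to the forecast. Second, the inequality is stable under small perturbations of the outcome distribution. Together, these properties let us nest the construction indefinitely *in the same coordinates*, which is what produces an exponent in $T$.

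Section 2 describes the outcome process and the weights. Section 3.1 states the inequality for level sets, and Section 3.2 gives the lower bounds. All proofs are in the appendices.

## 2. Methodology: lower bounds via balanced inverse weighting

### 2.1 Notation

Let $\Delta_K$ be the probability simplex in $\mathbb R^K$, and identify each class with a vertex. In round $t\in[T]$, a forecaster issues $p_t\in\Delta_K$ and then observes a vertex $y_t$. The forecast is a measurable function of $y_1,\dots,y_{t-1}$ and of a random seed independent of the outcomes. We write $|\cdot|$ for the Euclidean norm and $c,C$ for positive universal constants.

We consider four cumulative measures of calibration error:
$$\mathrm{ECE}:=\sum_{x}\Big\|\sum_{t:p_t=x}(y_t-x)\Big\|_1,\qquad \mathrm{SM}:=\sup_f\sum_{t}\langle f(p_t),y_t-p_t\rangle,$$
$$\mathrm{DIST}:=\min_{p'}\sum_t\|p_t-p_t'\|_1,\qquad \mathrm{SWAP}:=\sum_t|y_t-p_t|^2-\min_\theta\sum_t|y_t-\theta(p_t)|^2 .$$
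The supremum in the smooth calibration error $\mathrm{SM}$ is over $f:\Delta_K\to[-1,1]^K$ with $\|f(p)-f(p')\|_\infty\le\|p-p'\|_1$. The minimum in the distance from calibration $\mathrm{DIST}$ is over forecast sequences with zero ECE. The minimum in the Brier swap regret $\mathrm{SWAP}$ is over all maps $\theta:\Delta_K\to\Delta_K$. Lemma 5 records that
$$\mathrm{SM}\le3\,\mathrm{DIST},\qquad \max(\mathrm{SM},\mathrm{DIST})\le\mathrm{ECE}\le(KT\cdot\mathrm{SWAP})^{1/2}.\tag{1}$$
It therefore suffices to bound $\mathrm{SM}$ from below.

### 2.2 Balance-based certificates of miscalibration

Consider one level set $\{t:p_t=x\}$, and let $Z_0,Z_1,\dots$ be the residuals that it collects in successive periods. A forecaster may let these be large and then try to cancel them by issuing $x$ again at suitable times. To rule this out, we seek a bounded martingale $f_0,f_1,\dots,f_n$ with $\langle f_i,Z_i\rangle\ge|Z_i|$ for all $i$. Given one,
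$$\sum_iE|Z_i|\le\sum_iE\langle f_i,Z_i\rangle=E\Big\langle f_n,\sum_iZ_i\Big\rangle\le\|f_n\|_{L^\infty}\,E\Big|\sum_iZ_i\Big|.\tag{2}$$

When the outcome mean is far from $x$, the direction of the residual is known and $f_i$ can be prepared in advance. When the mean comes close to $x$, the residual can point anywhere. We must then discard the current weight and start again, which would destroy the martingale property.

Inverse probability weighting repairs this. If $A$ indicates that the weight is retained, the minimizer of the tailored loss $\alpha\mapsto E[A\alpha^2-2\alpha]$ satisfies the balance equation $E[A\alpha]=1$. Multiplying retained weights by $\alpha$ thus restores their mean. As in causal inference, the weights remain stable only under good overlap, and we design the outcomes to provide it for every $x$ at once.

### 2.3 The outcome process

Fix an integer $L\ge1$, and set
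$$b=2^L,\quad R=256L^2,\quad m=\lceil128L^2\log(8R^2)\rceil+256L,\quad k=mL,$$
$$\delta=\frac1{4\sqrt L},\qquad\rho=\frac1{9L},\qquad\gamma=\frac1{42L},\qquad\beta=\frac{\sqrt m}{4k}.$$

A *node* of depth $j\in[L]$ is a binary string of length $j$. A *leaf* is a node of depth $L$. We identify the leaves, in lexicographic order, with $0,\dots,b-1$. For a leaf $s$, let $s|j$ be its prefix of length $j$. If the $j$th bit $s_j$ is zero, let $s^{(j)}$ be the right sibling of $s|j$, obtained by changing that bit to one. A node is *revealed* at the first leaf of which it is a prefix.

Lemma 6 provides fixed unit vectors $u_{\nu,a}\in\{\pm m^{-1/2}\}^m$, indexed by nodes $\nu$ and labels $a\in[R]$, with the following properties.

**(C1)** *Near orthogonality along paths:* If leaves $s<i$ first differ in position $\ell$, then, for all labels $a_j,a_j'$,
$$\sum_{j>\ell:\,s_j=0}\big|\langle u_{s^{(j)},a_j},u_{i|j,a_j'}\rangle\big|\le\frac18 .$$

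**(C2)** *Overlap:* For every depth $j$ and unit vector $e\in\mathbb R^m$, fewer than $64L$ pairs $(\nu,a)$ of depth $j$ satisfy $|\langle u_{\nu,a},e\rangle|>\delta$.

Each node independently draws a uniform label $a_\nu$ and a uniform sign $\sigma_\nu$, and sets $v_\nu=\sigma_\nu u_{\nu,a_\nu}$. A *block* is the resulting sequence
$$z_i=(v_{i|1},\dots,v_{i|L})\in(\mathbb R^m)^L=\mathbb R^k,\qquad i=0,\dots,b-1 .$$
Every $z_i$ has norm $\sqrt L$. Alg. 1 nests independent blocks at geometrically decreasing scales.

> **Algorithm 1: Oblivious outcome process**
>
> **Require:** horizon $T$, depth $L$, number of classes $K\ge k+1$
>
> 1. Set $J=\max\{1,\lceil\log_bT\rceil\}$.
> 2. For each word $\omega$ over $\{0,\dots,b-1\}$ of length $0,\dots,J-1$, draw an independent block $(z_i^\omega)_i$.
> 3. For $t\le b^J$, write $t-1$ in base $b$ as $i_1\cdots i_J$, and set $Q_t=\sum_{g=0}^{J-1}\rho^g z^{i_1\cdots i_g}_{i_{g+1}}$.
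> 4. Let the first $k$ coordinates of $q_t$ be $q^\circ+\beta Q_t$, where $q^\circ=(2k)^{-1}(1,\dots,1)$. Give the remaining mass to class $k+1$.
> 5. **Return** outcomes $y_1,\dots,y_T$ that, given all blocks, are independent with means $q_1,\dots,q_T$.

Since $\|Q_t\|_\infty\le2m^{-1/2}$, the first $k$ coordinates of $q_t$ lie in $[0,1/k]$. Hence $q_t\in\Delta_K$.

### 2.4 Balanced inverse weights

Fix a block and a point $x=(x_1,\dots,x_L)\in(\mathbb R^m)^L$. Put $\hat x_j=x_j/|x_j|$, with the convention $0/0=0$. A node $\nu$ of depth $j$ is *aligned* if $|\langle v_\nu,\hat x_j\rangle|>\delta$. Set $A_0=0$. For $i\ge1$, let $A_i$ indicate that no node revealed at $i$ is aligned, and let $\pi_i=P(A_i=1)$ be its propensity. We call $i$ a *restart* if $A_i=0$.

We minimize two losses of the tailored form:
$$\alpha_i:=\arg\min_{\alpha\in\mathbb R}E[A_i\alpha^2-2\alpha]=\frac1{\pi_i},$$
$$\phi_\nu:=\arg\min_{\phi\in\mathbb R^m:\,\phi\perp x_j}\big\{|\phi|^2-2\langle\phi,v_\nu\rangle\big\}=v_\nu-\langle v_\nu,\hat x_j\rangle\hat x_j .$$
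We regard $\phi_\nu$ as an element of $(\mathbb R^m)^L$ supported on the $j$th factor. The minimizers satisfy the exact balance equations
$$E[A_i\alpha_i]=1,\qquad\langle\phi_\nu,x\rangle=0.\tag{3}$$
The first preserves the martingale property across restarts. The second removes the first-order effect of the forecast value, so that $x$ enters our bounds through $\delta^2$ rather than $\delta$.

For $i\ge1$, let $\nu(i)$ be the shallowest node revealed at $i$. It is the prefix of $i$ that ends at its last nonzero bit.

> **Algorithm 2: Balanced inverse weights for one level set**
>
> **Require:** a block, a point $x$, residuals $Z_i$ adapted to a filtration $(\mathcal F_i)$
>
> 1. Set $d_i=Z_i/|Z_i|$ for each $i$, and $f_0=d_0$.
> 2. **For** $i=1,\dots,b-1$:
>    - Let $s$ be the last restart before $i$.
>    - Set $\psi_i=30\sqrt L\,\phi_{\nu(i)}$ if $\nu(i)=s^{(j)}$ for some $j$, and $\psi_i=0$ otherwise.
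>    - Set $r_i=E[(1-A_i)d_i\mid\mathcal F_{i-1}]$.
>    - Set $f_i=(1-A_i)d_i+A_i\alpha_i\,(f_{i-1}-r_i+\psi_i)$.
> 3. **Return** $f_0,\dots,f_{b-1}$.

The leaves after a restart $s$ are partitioned among the subtrees rooted at the nodes $s^{(j)}$. On entering one of these subtrees, the weight acquires a mean-zero increment that is correlated with every $z_i$ in the subtree. At most $L$ such increments are needed, although a block has $2^L$ leaves. This disparity drives the lower bound.

## 3. Theoretical properties

### 3.1 Residuals do not cancel within level sets

Consider a block, a fixed $x\in\mathbb R^k$, a filtration $(\mathcal F_i)_{i=-1}^{b-1}$, and random vectors $Z_0,\dots,Z_{b-1}$. We impose two conditions.

**(D1)** *Fresh randomness:* The labels and signs of the nodes revealed at $i$ are $\mathcal F_i$-measurable and jointly independent of $\mathcal F_{i-1}$.

**(D2)** *Residual direction:* $Z_i$ is bounded and $\mathcal F_i$-measurable, and $Z_i=W_i(z_i+\zeta_i-x)$ for some $W_i\ge0$ and some $\zeta_i$ with $|\zeta_i|\le1/(8\sqrt L)$.

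**Theorem 1 (No cancellation).** *Under Conditions C1–C2 and D1–D2,*
$$E\Big|\sum_{i=0}^{b-1}Z_i\Big|\ge\frac1{42L}\sum_{i=0}^{b-1}E|Z_i| .$$

Theorem 1 reverses the triangle inequality for $2^L$ terms at a cost that is only linear in $L$. The masses $W_i$ and perturbations $\zeta_i$ may depend arbitrarily on the past and on $z_i$. In particular, $Z_i$ can have any direction when $z_i$ is close to $x$.

The perturbations absorb all finer scales of Alg. 1, so the theorem applies once at each scale. Over $J$ scales, the horizon grows by the factor $2^{LJ}$, while the bound on the average error shrinks only by $\mathrm{poly}(L)^J$.

### 3.2 Lower bounds for sequential calibration

The following theorem is our main result. It places no restriction on the forecaster's computation, its randomization, or the number of distinct forecasts that it issues.

**Theorem 2 (Curse of dimensionality).** *There are universal constants $c,C>0$ such that the following holds with $g_K:=C(\log K)^{4/3}/K^{1/3}$. For all $K\ge2$ and $T\ge1$, there is a distribution of $(y_1,\dots,y_T)$ under which every forecaster satisfies*
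$$E[\mathrm{SM}]\ge cK^{-5/2}\,T^{1-g_K}.$$

The distribution does not depend on the forecaster. By averaging, each forecaster incurs this expected error on some deterministic sequence.

**Corollary 3 (Minimax exponents).** *Fix $K\ge2$. Let $V_T$ be the minimax expected value of any one of $\mathrm{SM}$, $\mathrm{DIST}$ and $\mathrm{ECE}$. Then*
$$1-g_K\le\liminf_{T\to\infty}\frac{\log V_T}{\log T}\le\limsup_{T\to\infty}\frac{\log V_T}{\log T}\le1-\frac1{K+1}.$$
*For $\varepsilon\le c^2K^{-5}/9$, the inequality $V_T\le\varepsilon T$ requires $T\ge\varepsilon^{-1/(2g_K)}$. Moreover, the minimax expected Brier swap regret is at least $c^2K^{-6}T^{1-2g_K}$.*

The upper bound in the first display is classical. The last statement has a consequence for online convex optimization. For smooth, strongly convex losses in dimension $d$, Fishelson et al. (2025b) obtain swap regret $\tilde O(T^{d/(d+2)})$. Corollary 3 shows that no dimension-free exponent below one is possible, even for squared loss.

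With two classes, a single nonincreasing weight function certifies miscalibration, and isotonic regression detects it. Let $\hat r$ be the least squares nonincreasing regression of the residuals $y_{t,1}-p_{t,1}$ on the forecasts $p_{t,1}$.

**Theorem 4 (Binary outcomes).** *For all $K\ge2$ and $T\ge1$, there is a distribution of outcomes, supported on two classes, under which every forecaster satisfies*
$$E[\mathrm{SM}]\ge\frac{\sqrt T}7,\qquad E[\mathrm{DIST}]\ge\frac{\sqrt T}{21},\qquad E\sum_{t=1}^T|\hat r(p_{t,1})|\ge\frac{\sqrt T}7 .$$

Qiao and Zheng (2024) and Arunachaleswaran et al. (2025) give binary forecasters with expected distance from calibration $O(\sqrt T)$ on every sequence. The binary minimax rate is therefore $\Theta(\sqrt T)$.

## 4. Conclusion

We showed that the exponent of sequential calibration must approach one as the number of classes grows, even for smooth calibration and oblivious outcomes. The proof rests on inverse weights that stay bounded and exactly balanced within each level set of the forecasts.

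We have not determined the exact exponent. Its distance from one lies between $1/(K+1)$ and $\tilde O(K^{-1/3})$, and we do not know which power of $K$ is correct. Our constants are also large: the explicit exponent in (6) below exceeds $2/3$ only when $K$ is about $10^{10}$. Theorem 2 thus describes the dependence on $K$, and does not improve the known ECE bounds for small $K$.

## References

- E. R. Arunachaleswaran, N. Collina, A. Roth, and M. Shi. An elementary predictor obtaining $2\sqrt T+1$ distance to calibration. *SODA*, 2025.
- J. Błasiok, P. Gopalan, L. Hu, and P. Nakkiran. A unifying theory of distance from calibration. *STOC*, 2023.
- Y. Dagan, C. Daskalakis, M. Fishelson, and N. Golowich. From external to swap regret 2.0. *STOC*, 2024.
- Y. Dagan, C. Daskalakis, M. Fishelson, N. Golowich, R. Kleinberg, and P. Okoroafor. Breaking the $T^{2/3}$ barrier for sequential calibration. *STOC*, 2025.
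- C. Daskalakis, G. Farina, N. Golowich, T. Sandholm, and B. H. Zhang. A lower bound on swap regret in extensive-form games. arXiv preprint, 2024.
- A. P. Dawid. The well-calibrated Bayesian. *Journal of the American Statistical Association*, 1982.
- M. Fishelson, N. Golowich, M. Mohri, and J. Schneider. High-dimensional calibration from swap regret. *NeurIPS*, 2025a.
- M. Fishelson, R. Kleinberg, P. Okoroafor, R. Paes Leme, J. Schneider, and Y. Teng. Full swap regret and discretized calibration. *ALT*, 2025b.
- D. P. Foster and R. V. Vohra. Calibrated learning and correlated equilibrium. *Games and Economic Behavior*, 1997.
- D. P. Foster and R. V. Vohra. Asymptotic calibration. *Biometrika*, 1998.
- S. Hart. Calibrated forecasts: The minimax proof. arXiv preprint, 2022.
- S. M. Kakade and D. P. Foster. Deterministic calibration and Nash equilibrium. *Journal of Computer and System Sciences*, 2008.
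- S. Mannor and G. Stoltz. A geometric proof of calibration. *Mathematics of Operations Research*, 2010.
- B. Peng. High dimensional online calibration in polynomial time. arXiv preprint, 2025.
- B. Peng and A. Rubinstein. Fast swap regret minimization and applications to approximate correlated equilibria. *STOC*, 2024.
- M. Qiao and G. Valiant. Stronger calibration lower bounds via sidestepping. *STOC*, 2021.
- M. Qiao and L. Zheng. On the distance from calibration in sequential prediction. *COLT*, 2024.
- W. Schachermayer. The fundamental theorem of asset pricing under proportional transaction costs in finite discrete time. *Mathematical Finance*, 2004.
- L. van der Laan, Z. Lin, M. Carone, and A. Luedtke. Stabilized inverse probability weighting via isotonic calibration. *CLeaR*, 2025.
- Q. Zhao. Covariate balancing propensity score by tailored loss functions. *Annals of Statistics*, 2019.

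## Appendix A. Notation and Lemmas

### A.1 Notation

For $p\in\mathbb R^K$, let $p_{1:k}$ denote its first $k$ coordinates. For $h\in(0,1]$ and $x\in h\mathbb Z^k$, define the tent function and the associated residual by
$$w_x(p)=\prod_{l=1}^k\Big(1-\frac{|p_l-x_l|}h\Big)_+,\qquad S_x=\sum_{t=1}^Tw_x(p_t)\{(y_t)_{1:k}-x\}.$$
The tent functions sum to one, and only finitely many are nonzero on $\Delta_K$. They serve as smoothed level sets, as in Kakade and Foster (2008).

### A.2 Lemmas

**Lemma 5 (Comparison of errors).** *The inequalities (1) hold. In addition,*
$$\sum_x|S_x|\le\frac2h\,\mathrm{SM}+h\sqrt k\,T.$$

*Proof.* Let $f$ be admissible for $\mathrm{SM}$, and let $p'$ have zero ECE. Then $\sum_t\langle f(p_t'),y_t-p_t'\rangle=0$. Since $\|y_t-p_t\|_1\le2$,
$$\sum_t\langle f(p_t),y_t-p_t\rangle=\sum_t\big\{\langle f(p_t)-f(p_t'),y_t-p_t\rangle+\langle f(p_t'),p_t'-p_t\rangle\big\}\le3\sum_t\|p_t-p_t'\|_1 .$$
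Thus $\mathrm{SM}\le3\,\mathrm{DIST}$. Grouping the rounds by forecast gives $\mathrm{SM}\le\mathrm{ECE}$.

Let $n_x$ and $\bar y_x$ be the size and mean outcome of the level set $\{t:p_t=x\}$. Replacing each forecast $x$ by $\bar y_x$ gives a sequence with zero ECE, so $\mathrm{DIST}\le\mathrm{ECE}$. Since $\mathrm{SWAP}=\sum_xn_x|\bar y_x-x|^2$, the last inequality in (1) follows from Cauchy–Schwarz.

For the final claim, take $f(p)=\frac h2\sum_xw_x(p)S_x/|S_x|$, padded with zeros. Changing one coordinate at a time shows that $\sum_x|w_x(p)-w_x(p')|\le\frac2h\|p-p'\|_1$, so $f$ is admissible. Moreover, $w_x(p)>0$ implies $|p_{1:k}-x|\le h\sqrt k$. Therefore
$$\sum_x|S_x|\le\frac2h\sum_t\langle f(p_t),y_t-p_t\rangle+h\sqrt k\,T.\qquad\blacksquare$$

**Lemma 6 (Existence of the vectors).** *For every $L\ge1$, there are vectors $u_{\nu,a}$ satisfying Conditions C1 and C2.*

*Proof.* Draw the vectors independently and uniformly from $\{\pm m^{-1/2}\}^m$.

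For C1, fix $s<i$ and the labels. For $j>\ell$, the nodes $s^{(j)}$ and $i|j$ differ in position $\ell$. Each inner product in C1 is thus an average of $m$ independent signs, and the inner products are independent across depths. By Hoeffding's inequality, any fixed signed sum of them exceeds $1/8$ with probability at most $e^{-m/(128L)}$.

There are at most $4^L$ pairs of leaves, $R^{2L}$ choices of labels, and $2^L$ choices of signs. Hence C1 fails with probability at most
$$(8R^2)^Le^{-m/(128L)}\le e^{-2}.$$

For C2, put $n=64L$, so that $n\delta^2=4$. If C2 fails at some depth, there is a signed sum $Y$ of the vectors of $n$ distinct pairs at that depth with $|Y|>n\delta=2\sqrt n$.

For a fixed signed sum, the coordinates $Y_l$ are independent and sub-Gaussian with variance proxy $n/m$. Consequently, $E\exp\{mY_l^2/(4n)\}\le\sqrt2$, and
$$P(|Y|^2>4n)\le2^{m/2}e^{-m}\le e^{-m/2}.$$
Each depth has at most $(2^{L+1}R)^n\le(8R^2)^{64L^2}$ signed sums. Since $m/2\ge64L^2\log(8R^2)+128L$, Condition C2 fails with probability at most $Le^{-128L}$.

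The two failure probabilities sum to less than one. $\blacksquare$

**Lemma 7 (Stability and balance).** *Under Conditions C2 and D1, for every $x$:*

1. *$\sum_{i\ge1}(1-\pi_i)\le1/4$.*
2. *Every product of the $\alpha_i$ over distinct indices lies in $[1,4/3]$.*
3. *The weights $(f_i)$ of Alg. 2 form a martingale with respect to $(\mathcal F_i)$.*

*Proof.* A node $\nu$ of depth $j$ is aligned with probability $R^{-1}\#\{a:|\langle u_{\nu,a},\hat x_j\rangle|>\delta\}$. By C2, these probabilities sum to at most $64L/R$ at each depth. Each node is revealed exactly once, so
$$\sum_{i\ge1}(1-\pi_i)\le\frac{64L^2}R=\frac14 .$$
The second claim follows from $\prod_i\pi_i\ge1-\sum_i(1-\pi_i)\ge3/4$.

For the third claim, D1 and (3) give $E[A_i\alpha_i\mid\mathcal F_{i-1}]=1$. The case that applies in the definition of $\psi_i$ is determined by $\mathcal F_{i-1}$. Flipping the fresh sign $\sigma_{\nu(i)}$ negates $\phi_{\nu(i)}$ and leaves $A_i$ unchanged, so $E[A_i\psi_i\mid\mathcal F_{i-1}]=0$. Therefore
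$$E[f_i\mid\mathcal F_{i-1}]=r_i+(f_{i-1}-r_i)=f_{i-1}.\qquad\blacksquare$$

## Appendix B. Proofs of Theorems

### B.1 Proof of Theorem 1

Write $U_i=z_i+\zeta_i-x$, so that $Z_i=W_iU_i$. Note that $|z_i+\zeta_i|\le2\sqrt L$.

Suppose first that $|x|>3\sqrt L$. Then
$$\langle-x/|x|,U_i\rangle\ge|x|-2\sqrt L\ge\tfrac15\big(|x|+2\sqrt L\big)\ge\tfrac15|U_i|.$$
Multiplying by $W_i$ and summing over $i$ proves the claim in this case.

Suppose now that $|x|\le3\sqrt L$, so that $|U_i|\le5\sqrt L$. Let $(f_i)$ be the output of Alg. 2. By Lemma 7 and (2), it suffices to show that, on every sample path and for every $i$,
$$|f_i|\le42L\qquad\text{and}\qquad\langle f_i,Z_i\rangle\ge|Z_i|.\tag{4}$$
At a restart we have $f_i=d_i$, and (4) is immediate. Assume therefore that $A_i=1$. Let $s<i$ be the last restart, and let $\ell$ be the first position in which $s$ and $i$ differ. Then $s_\ell=0$ and $s^{(\ell)}=i|\ell$.

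*Step 1: the size of the weight.* For $s<n\le i$, put $\kappa_n=\alpha_n\alpha_{n+1}\cdots\alpha_i\in[1,4/3]$. Unrolling the recursion gives
$$f_i=\xi+\sum_{n=s+1}^i\kappa_n\psi_n,\qquad\xi:=\kappa_{s+1}d_s-\sum_{n=s+1}^i\kappa_nr_n .$$
Since $|r_n|\le1-\pi_n$, Lemma 7 gives $|\xi|\le\frac43(1+\frac14)<2$.

Consider $j$ with $s_j=0$. The node $s^{(j)}$ is revealed at a leaf $n>s$, and $\nu(n)=s^{(j)}$ at that leaf. We have $n\le i$ exactly when $j\ge\ell$. It follows that, for some $\lambda_j\in[1,4/3]$,
$$f_i=\xi+30\sqrt L\,G,\qquad G:=\sum_{j\ge\ell:\,s_j=0}\lambda_j\phi_{s^{(j)}} .$$
The vectors $\phi_{s^{(j)}}$ lie in different factors of $(\mathbb R^m)^L$ and have norm at most one. Hence $|G|\le\frac43\sqrt L$ and $|f_i|\le40L+2\le42L$.

*Step 2: the direction of the weight.* All nodes $s^{(j)}$ and $i|j$ with $j\ge\ell$ are revealed in $(s,i]$. This interval contains no restart, so none of these nodes is aligned. By the second balance equation in (3),
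$$\langle\phi_{s^{(j)}},z_i-x\rangle=\langle v_{s^{(j)}},v_{i|j}\rangle-\langle v_{s^{(j)}},\hat x_j\rangle\langle\hat x_j,v_{i|j}\rangle .$$
The last product has absolute value at most $\delta^2=1/(16L)$. The first inner product on the right equals one for $j=\ell$. By C1, its absolute values for $j>\ell$ sum to at most $1/8$. Accounting also for $\zeta_i$, we obtain
$$\langle G,U_i\rangle\ge(1-\delta^2)-\frac43\Big(\frac18+L\delta^2\Big)-\frac43\sqrt L\cdot\frac1{8\sqrt L}\ge\frac{15}{16}-\frac14-\frac16>\frac12 .$$
Thus $\langle f_i,U_i\rangle\ge15\sqrt L-2|U_i|\ge|U_i|$. Multiplying by $W_i\ge0$ completes the proof of (4). $\blacksquare$

### B.2 Proof of Theorem 2

Fix $L$ with $k+1\le K$. Generate the outcomes by Alg. 1, using the vectors of Lemma 6. Let $\mathcal Q$ be the $\sigma$-field generated by the labels and signs of all blocks.

*Step 1: removal of outcome noise and forecaster randomness.* For a grid point $x\in h\mathbb Z^k$, define
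$$\tilde x=\frac{x-q^\circ}\beta,\qquad\bar w_t(x)=E[w_x(p_t)\mid\mathcal Q]\quad(t\le T).$$
Set $\bar w_t(x)=0$ for $T<t\le b^J$.

Given $\mathcal Q$, the joint law of the seed and $y_1,\dots,y_{t-1}$ depends only on $Q_1,\dots,Q_{t-1}$. Hence $\bar w_t(x)$ is a function of $Q_1,\dots,Q_{t-1}$. Also, $\sum_x\bar w_t(x)=1$ for $t\le T$.

Given $\mathcal Q$, the outcome $y_t$ has mean $q_t$ and is independent of $p_t$. Jensen's inequality therefore gives
$$E|S_x|\ge E\big|E[S_x\mid\mathcal Q]\big|=\beta\,E\Big|\sum_t\bar w_t(x)(Q_t-\tilde x)\Big| .$$

*Step 2: iteration over scales.* Fix $x$. For a word $\omega$ of length $g\le J$, let $I_\omega$ be the set of rounds $t$ for which the base-$b$ expansion of $t-1$ begins with $\omega$. Define
$$D_\omega=\sum_{t\in I_\omega}\bar w_t(x)(Q_t-\tilde x).$$
We claim that, for $g<J$,
$$E|D_\omega|\ge\gamma\sum_{i=0}^{b-1}E|D_{\omega i}|.\tag{5}$$

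Let $c_\omega$ be the sum of the first $g$ terms of $Q_t$, which is the same for all $t\in I_\omega$. For $t\in I_{\omega i}$,
$$Q_t=c_\omega+\rho^g(z_i^\omega+\eta_t),\qquad|\eta_t|\le\frac{\rho\sqrt L}{1-\rho}\le\frac1{8\sqrt L}.$$
It follows that
$$\rho^{-g}D_{\omega i}=W_i(z_i^\omega+\zeta_i-x'),\qquad x':=\rho^{-g}(\tilde x-c_\omega),$$
where $W_i=\sum_{t\in I_{\omega i}}\bar w_t(x)$ and $\zeta_i$ is a convex combination of the $\eta_t$.

Let $\mathcal F_{-1}$ be generated by the labels and signs that enter $c_\omega$, together with those that enter some $Q_t$ before $I_\omega$. For $i\ge0$, let $\mathcal F_i$ add to $\mathcal F_{i-1}$ the labels and signs that enter some $Q_t$ with $t\in I_{\omega i}$.

Then $x'$ is $\mathcal F_{-1}$-measurable, and $D_{\omega i}$ is bounded and $\mathcal F_i$-measurable by Step 1. The nodes of the block $z^\omega$ that are revealed at $i$ enter neither $c_\omega$ nor any earlier round. Their labels and signs are thus independent of $\mathcal F_{i-1}$.

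Conditions D1 and D2 therefore hold, with the point $x'$, conditionally on each atom of the finite $\sigma$-field $\mathcal F_{-1}$. Applying Theorem 1 on each atom and averaging proves (5). Iterating (5) from the empty word gives
$$E|S_x|\ge\beta\gamma^J\sum_{t=1}^TE\big[\bar w_t(x)\,|Q_t-\tilde x|\big].$$

*Step 3: unpredictability at the finest scale.* The vector $Q_t$ contains a term $\sigma v$, with $|v|=\rho^{J-1}$, contributed by the leaf of its finest block. The sign $\sigma$ is independent of all other labels and signs, and it enters no earlier $Q_{t'}$. Since $\frac12(|a+v|+|a-v|)\ge|v|$ for every vector $a$,
$$E\big[\bar w_t(x)\,|Q_t-\tilde x|\big]\ge\rho^{J-1}E[\bar w_t(x)].$$
Summing over $x$ and $t$ yields
$$\sum_xE|S_x|\ge\tau T,\qquad\tau:=\beta\gamma(\gamma\rho)^{J-1}\le1 .$$

*Step 4: choice of parameters.* Take $h=\tau/(2\sqrt k)$. Lemma 5 gives
$$E[\mathrm{SM}]\ge\frac h2\big(\tau-h\sqrt k\big)T=\frac{\tau^2T}{8\sqrt k}.$$
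We have $\gamma\rho=1/(378L^2)$, $\beta^2=1/(16kL)$, and $J-1\le L^{-1}\log_2T$. Substituting,
$$E[\mathrm{SM}]\ge\frac{T^{\,1-2L^{-1}\log_2(378L^2)}}{225792\,k^{3/2}L^3}.\tag{6}$$

By definition, $L^3\le k\le C_0L^3\log(2L)$ for a universal constant $C_0$. Hence there are universal constants $c_0$ and $K_0$ such that, for all $K\ge K_0$, the choice $L=\lfloor c_0(K/\log K)^{1/3}\rfloor$ satisfies $L\ge1$ and $k+1\le K$. With this choice,
$$k^{3/2}L^3\le K^{5/2},\qquad\frac{2\log_2(378L^2)}L\le\frac{C(\log K)^{4/3}}{K^{1/3}} .$$
This proves the theorem for $K\ge K_0$.

For $2\le K<K_0$, enlarge $C$ so that $g_K\ge1/2$, and apply Theorem 4, whose proof below is independent of this one. $\blacksquare$

### B.3 Proof of Corollary 3

Theorem 2 and (1) give $V_T\ge\frac c3K^{-5/2}T^{1-g_K}$, which proves the lower bound on the exponent. If $V_T\le\varepsilon T$ and $\varepsilon\le c^2K^{-5}/9$, then
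$$T^{g_K}\ge\frac{cK^{-5/2}}{3\varepsilon}\ge\varepsilon^{-1/2}.$$
By (1) and Jensen's inequality, $E[\mathrm{SWAP}]\ge(E[\mathrm{SM}])^2/(KT)$, which gives the bound on swap regret.

For completeness, we recall the minimax argument for the upper bound (Hart, 2022). Restrict the forecasts to an $\ell_1$ net of $\Delta_K$ with radius $h$ and $N=O_K(h^{1-K})$ points. The resulting game is finite. By the minimax theorem, we may assume that the forecaster knows the conditional law of each outcome given the past.

Let the forecaster round that law to the net. Rounding contributes at most $hT$ to the ECE. The remaining residual at each net point $x$ is a martingale, with expected $\ell_1$ norm at most $(K\,E[n_x])^{1/2}$. Hence
$$E[\mathrm{ECE}]\le hT+(KNT)^{1/2}.$$
Taking $h=T^{-1/(K+1)}$ and using (1) completes the proof. $\blacksquare$

### B.4 Proof of Theorem 4

We use only the first two classes, and write $y_t\in\{0,1\}$ and $p_t\in[0,1]$ for first coordinates. Put $\lambda=T^{-1/2}$ and $q_1=1/2$. Given the past outcomes, draw $y_t\sim\mathrm{Bernoulli}(q_t)$ and set
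$$q_{t+1}=q_t+\lambda(y_t-q_t)\in[0,1].$$
This law does not depend on the forecasts. The sequence $(q_t)$ is a martingale, and $E[q_{t+1}(1-q_{t+1})]=(1-\lambda^2)E[q_t(1-q_t)]$. Thus $E[q_t(1-q_t)]=\frac14(1-\lambda^2)^{t-1}$.

Consider the weight function $F(p)=q_{T+1}-p$. On $[0,1]$ it is nonincreasing, 1-Lipschitz, and bounded by one in absolute value. Conditioning on the history through round $t$, and then on the history through round $t-1$, gives
$$E[F(p_t)(y_t-p_t)]=E[(q_{t+1}-p_t)(y_t-p_t)]=E[(q_t-p_t)^2]+\lambda E[q_t(1-q_t)] .$$
Summing over $t$,
$$E\sum_{t=1}^TF(p_t)(y_t-p_t)\ge\frac{1-(1-\lambda^2)^T}{4\lambda}\ge\frac{1-e^{-1}}4\sqrt T\ge\frac{\sqrt T}7 .$$
The function $f=(F,0,\dots,0)$ is admissible for $\mathrm{SM}$ on every sample path. This proves the first claim, and the second follows from (1).

Finally, $\hat r$ is a projection onto the cone of nonincreasing functions. Its first-order conditions give $\sum_t\theta(p_t)\{y_t-p_t-\hat r(p_t)\}\le0$ for every nonincreasing $\theta$. Taking $\theta=F$ yields
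$$\sum_tF(p_t)(y_t-p_t)\le\sum_tF(p_t)\,\hat r(p_t)\le\sum_t|\hat r(p_t)|,$$
and taking expectations proves the third claim. $\blacksquare$
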